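\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bg}{{\bf g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\dd}{\partial}
\newcommand{\wtM}{\widetilde{M}}
\newcommand{\wtE}{\widetilde{E}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}

\begin{document}
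\title{Monomialization of singular metrics in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We monomialize analytic $2$-symmetric tensors, possibly degenerate, on real analytic manifolds and singular sub-varieties of any dimension. Near a compact set and after an orbifold modification, the tensor is diagonal with monomial coefficients, and all of its principal line fields have only simple singularities. This extends a theorem of Grandjean on surfaces. The main step is the simultaneous reduction of singularities of any finite number of vector fields.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of a simpler version of the result}

An analytic $2$-symmetric tensor on a Riemannian manifold has orthogonal principal directions at each point. After blowings-up, these directions vary analytically in the pulled-back tangent bundle \cite{KP,Gr2}. As line fields on the blown-up manifold, however, they can still be very singular.

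Grandjean \cite{Gr} asks for a model on which the tensor is diagonal, its coefficients are monomials, and the diagonalizing foliations have only simple singularities. He calls this the \emph{Resolution Problem refined} and solves it for surfaces \cite[Theorem 7.1]{Gr}. The present paper treats all dimensions.

\smallskip
Two lines of earlier work are relevant. The first describes the inner metric of a singular variety up to quasi-isometry. It goes back to Hsiang \& Pati \cite{HP} for surfaces. See \cite{BBGM} for threefolds, and \cite{Ji} for a partial local result in higher dimension. These results concern neither a general tensor nor its principal directions.

The second is the reduction of singularities of \emph{one} vector field. It is due to Seidenberg \cite{Se} in dimension two. In dimension three it is due to Panazzolo \cite{Pan} and McQuillan \& Panazzolo \cite{MP}, and Cano, Roche \& Spivakovsky \cite{CRS} approach it through valuations. For one rational vector field on a complex projective variety of any dimension, a reduction to elementary form, also through valuations, appears in \cite[Appendix C]{EC}. We do not use these results.

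A tensor in dimension $n$ has $n$ principal line fields, and they must be reduced \emph{on the same model}. On a surface they can be treated in turn, because point blowings-up preserve simple singularities. This fails from dimension three on. For instance, blowing up the curve $\{y=z-x^2=0\}$ turns $\dd_x$ into the nilpotent field $y\dd_x-2x\dd_{z'}$. So the blowings-up needed for one field can undo the reduction of another.

\smallskip
A vector field is \emph{elementary} at a point if it does not vanish there, or if its linear part is not nilpotent. A zero is a \emph{node} if all the eigenvalues lie on a single ray $\Q_{>0}\lambda$ with $\lambda\neq0$. An elementary zero which is not a node is a \emph{simple singularity}. In dimension two this is Seidenberg's notion.

An \emph{orbifold modification} of a manifold $U$ is a proper surjective analytic mapping $\sigma:(\wtM,\wtE)\to(U,Z)$ with the following properties. The set $Z$ is a nowhere dense sub-variety, and $\wtE=\sigma^{-1}(Z)$ is a simple normal crossing divisor (snc-divisor) of the manifold $\wtM$. A finite group acts on $\wtM$ and makes $\wtM\setminus\wtE\to U\setminus Z$ a principal covering. Thus the quotient orbifold maps isomorphically to $U$ over $U\setminus Z$.

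Our main result is Theorem \ref{thm:main}. For singular sub-varieties it takes the following simpler form.

\begin{theorem}\label{thm:simpler}
Let $X_0$ be a sub-variety of an analytic Riemannian manifold $(M_0,\bg_0)$, defined by a coherent ideal, in which the regular points of dimension $n\geq2$ are dense. Let $\kappa$ be an analytic $2$-symmetric tensor on $M_0$. Every compact subset of $X_0$ has a neighbourhood which is the image of an $n$-manifold $\wtM$ under a proper, generically finite, analytic mapping $\sigma$, such that locally on $\wtM$
\[
\sigma^*\bg_0=\sum_{i=1}^n(\cM_i\omega_i)^2,\qquad \sigma^*\kappa=\sum_{i=1}^n\lambda_i(\cM_i\omega_i)^2 .
\]
Here the $\omega_i$ are analytic $1$-forms and the $\cM_i$ are monomials in an snc-divisor $\wtE$. Up to units, $\omega_1\wedge\dots\wedge\omega_n$ and the non-zero $\lambda_i$ are monomials as well. Each line field $\bigcap_{j\neq i}\ker\omega_j$ is generated by a vector field which is tangent to $\wtE$ and has only simple singularities.
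\end{theorem}

It rests on the following statement, which is the case $L=L_0$ of Theorem \ref{thm:fields}.

\begin{theorem}\label{thm:fields-simpler}
Let $\xi_1,\dots,\xi_m$ be non-zero analytic vector fields on a connected manifold of dimension at least two. Every compact subset has a neighbourhood with an orbifold modification $\sigma$ such that, locally, each $\sigma^*\xi_j$ is a Laurent monomial times a vector field which is tangent to $\wtE$ and has only simple singularities.
\end{theorem}

For surfaces, Grandjean uses only point blowings-up and needs no compactness. We work near a compact set, and we do not factor $\sigma$ into blowings-up with smooth centres. Some loss is unavoidable. Already for one field in dimension three, ordinary blowings-up in the singular locus do not suffice \cite[\S1.4]{Pan}, which is why \cite{Pan,MP} use weights and orbifolds. Moreover, we show in Appendix \ref{app:example} that $\sigma$ may have to modify points where the metric is non-degenerate and the eigenvalues are distinct.

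\smallskip
The proof scales the fields by independent parameters, $\theta_j=\tau_j\xi_j$, and first asks only that all the $\theta_j$ be \emph{free of poles}. Unlike elementarity, this property survives the gluing of local models. We then choose the $\tau_j$ as large as a finite set of test functions permits, and this forces elementarity.

The overall plan, valuations followed by patching, is that of Zariski and of \cite{CRS}. Our gluing is an equivariant form of Nagata's \cite{Na}. Section \ref{sec:marked} borrows marked objects and maximal contact from Hironaka's method, weighted centres and extra torus variables from \cite{ATW,Wl}, and privileged coordinates from sub-Riemannian geometry \cite{Be}. Principalization in the presence of one foliation is the subject of \cite{ABTW}.

\smallskip
Sections \ref{sec:setting} and \ref{sec:lattices} contain preliminaries. Section \ref{sec:princ} principalizes an ideal without harming any of several line fields. Section \ref{sec:marked} is the local algorithm. Section \ref{sec:stable} uses it to remove the poles of the $\theta_j$, locally and then globally. The main result is proved in Section \ref{sec:main}, and Appendix \ref{app:singular} transfers it to singular sub-varieties.

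\section{Setting -- Resolution of singularities}\label{sec:setting}

Manifolds and mappings are real analytic. Let $M$ be a connected manifold of dimension $n\geq2$. Every compact subset lies in a connected compact semianalytic subset $K$, which we fix. Let $R$ be the ring of germs of analytic functions along $K$, and let $L_0$ be its fraction field. The ring $R$ is regular and excellent, and its maximal ideals are the points of $K$. It satisfies the Jacobian criterion with respect to analytic vector fields. See \cite{Fr}, \cite[Ch.~VIII]{ABR} and \cite[\S30]{Mat}.

\emph{Schemes} are integral, separated and of finite type over $R$. A scheme defines an analytic space over a neighbourhood of $K$. Its real points form a manifold if the scheme is regular, and proper morphisms induce proper mappings. We shrink the neighbourhood of $K$ without comment.

For a finitely generated extension $F$ of $L_0$, let $T_F$ be the space of derivations of $F$ whose restriction to $R$ is an $F$-linear combination of analytic vector fields. These are the only derivations of $F$ that we consider. A derivation is \emph{regular} on a ring or a scheme if it preserves the ring or the structure sheaf. On a regular scheme $X$, the regular derivations form the tangent sheaf $T_X$, which is locally free. Valuations are non-negative on $R$, so they have finite rank by Abhyankar's inequality.

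\begin{theorem}[{\cite[Theorem 1.1.11]{Te}}]\label{thm:desing}
Let $X$ be a quasi-excellent Noetherian scheme of characteristic zero and $I$ an ideal sheaf. There is a sequence of blowings-up $X'\to X$, with centres over $V(I)\cup X_{\rm sing}$, such that $X'$ is regular and $I\cO_{X'}$ is principal and monomial in an snc-divisor. The sequence is functorial for regular morphisms.
\end{theorem}

\emph{Resolution} always means this one. By functoriality it is equivariant for finite groups and tori. A regular derivation $\theta$ which preserves $I$ lifts to a regular derivation on $X'$. Indeed, functoriality applied to the automorphism $\exp(\epsilon\theta)$ of $\widehat\cO_{X,p}[[\epsilon]]$ shows that $\theta$ preserves the successive centres, and a derivation lifts to the blowing-up of any ideal it preserves.

\section{Small derivations and lattices}\label{sec:lattices}

Let $(F,v)$ be a valued field with valuation ring $\cO_v$, maximal ideal $\fm_v$, and residue characteristic zero. A derivation $\eta$ is \emph{small} if $v(\eta f)>v(f)$ for all $f\neq0$. A \emph{lattice} in a finite-dimensional $F$-space is the $\cO_v$-span of a basis.

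Let $\nabla$ be an additive operator satisfying the Leibniz rule with respect to a small derivation. If $\nabla$ preserves a lattice $\Lambda$, it induces a linear operator on $\Lambda/\fm_v\Lambda$, called its \emph{reduction}. The next lemma is of a classical kind (compare \cite{GL}).

\begin{lemma}\label{lem:lattice}
Let $\nabla_1,\dots,\nabla_m$ be such operators. The characteristic polynomial of any given product of their reductions is the same on all lattices that they all preserve. It is multiplicative with respect to an invariant subspace and the quotient by it.
\end{lemma}
\begin{proof}
Two lattices have bases of the form $(e_i)$ and $(\mu_ie_i)$. The change of basis multiplies the off-diagonal entries of each $\nabla_l$ by the ratios $\mu_j/\mu_i$. It changes the diagonal entries by elements of $\fm_v$. The ratios cancel along every cycle of indices, so all products of reductions have the same traces on the two lattices. This gives the first claim. For the second, take the lattices induced on the subspace and on the quotient.
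\end{proof}

If a vector field $\eta$ vanishes at $p$ and is small for a valuation centred at $p$, then the reduction of $\ad\eta$ on the tangent lattice at $p$ is, up to sign, the linear part of $\eta$.

Suppose some formal vector fields in $N$ variables vanish at $0$ and have simultaneously strictly triangular linear parts. Choose coordinates so that $\eta(X_i)\in(X_{i+1},\dots,X_N)+\fm^2$ for each of them, and give $X_i$ the weight $N+i$. The resulting monomial valuation $w$ satisfies
\begin{equation}\label{eq:weights}
w(\eta f)\geq w(f)+1\quad\text{for all }f .
\end{equation}
In particular, a non-elementary germ is small for some valuation centred at the point. With Lemma \ref{lem:lattice} this gives two criteria at real points.
\begin{itemize}
\item[(E1)] If $\eta(f)/f$ is a unit at $p$ for some meromorphic $f$, then $\eta$ is elementary at $p$.
\item[(E2)] Let $p'\mapsto p$ under a birational morphism of regular schemes, and let $\eta$ be regular at both points. If $\eta$ is elementary at $p$, then it is elementary at $p'$.
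\end{itemize}

Nilpotent matrices need not be simultaneously triangular. For the linear parts of small derivations, they are.

\begin{lemma}\label{lem:solvable}
Let $C\subset\cO_v$ be a Noetherian ring, and let $T_C$ be a finite $C$-module of derivations of $C$, closed under brackets. Let $\eta_1,\dots,\eta_m\in T_C$ be small. If each $\ad\eta_j$ has nilpotent reduction on $\Lambda=\cO_vT_C$, then these reductions are simultaneously strictly triangular.
\end{lemma}
\begin{proof}
Let $\cL$ be the $\cO_v$-span of the $\eta_j$ and their iterated brackets. It is finitely generated because $C$ is Noetherian. It is closed under brackets and consists of small derivations. Hence $\fl=\cL/\fm_v\cL$ is a Lie algebra over the residue field.

We claim that $\fl$ is solvable. Choose $f$ with $\cL(f)\neq0$, and a generator $g$ of the $\cO_v$-module $\cL(f)$. The map $\zeta\mapsto\zeta(f)/g$ sends $\cL$ onto $\cO_v$. It sends brackets into $\fm_v$, because $v(\zeta\zeta'f)>v(\zeta'f)\geq v(g)$. Its kernel $\cL_1$ is a direct summand closed under brackets, and $[\fl,\fl]\subset\cL_1/\fm_v\cL_1$. The claim follows by induction on the rank.

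The action of $\cL$ on $F\Lambda/F\cL$ by brackets is $\cO_v$-linear in $\cL$, and it preserves the image $\Lambda_1$ of $\Lambda$. So $\fl$ acts on $\fl\oplus\Lambda_1/\fm_v\Lambda_1$. By Lemma \ref{lem:lattice}, a product of the $\ad\eta_j$ has the same characteristic polynomial on this space as on $\Lambda/\fm_v\Lambda$. Thus each $\eta_j$ acts nilpotently on it, and by Lie's theorem every non-empty product has trace zero. The associative algebra generated on $\Lambda/\fm_v\Lambda$ is therefore nilpotent.
\end{proof}

\section{Principalization in the presence of several line fields}\label{sec:princ}

A \emph{line field} on a regular scheme $X$ is an invertible subsheaf of $T_X$. It is \emph{elementary} at a point if its local generators are.

\begin{proposition}\label{prop:princ}
Let $\cF_1,\dots,\cF_m$ be line fields on a regular scheme $X$, and let $I\neq0$ be an ideal. There is a projective birational morphism $\pi:X'\to X$, an isomorphism outside $V(I)$, such that $X'$ is regular and $I\cO_{X'}$ is monomial with snc support $E'$. There are line fields $\cF_j'\subset\pi^*\cF_j$ on $X'$, tangent to $E'$ and equal to $\cF_j$ outside $E'$, such that at each real point
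\[
\text{either $\cF_j'$ is elementary, or }\cF_j'=\pi^*\cF_j .
\]
If $\cF_j$ is elementary at $\pi(p')$, then $\cF_j'$ is elementary at $p'$. The construction is equivariant for tori and finite groups which preserve $I$ and permute the $\cF_j$.
\end{proposition}
\begin{proof}
For an ideal $J$, let $D_jJ$ be the ideal generated by $J$ and $\cF_j(J)$. Let $\mathcal I$ be the family of all ideals $D_{j_1}\cdots D_{j_l}I$ with $l\geq0$. Passing to a subsequence of the word $j_1\cdots j_l$ gives a smaller ideal. By Higman's lemma \cite{Hig}, every infinite sequence of words has an infinite subsequence in which each word is a subsequence of the next. As $X$ is Noetherian, \emph{the family $\mathcal I$ is finite}.

Blow up the product of the members of $\mathcal I$. Then blow up the product of the fractional ideals
\[
\mathcal C_j=\sum_{J\in\mathcal I}D_jJ\cdot J^{-1}\ \supset\ \cO ,
\]
and call the result $X_1$. Near a point of $X_1$, let $g_J\in J$ generate $J$. Then $\mathcal C_j$ is generated by one of the quotients $g_{D_jJ}/g_J$, say $c_j$. The local ring is a localization of an $\cO_X$-algebra generated by the $f/g_J$, for $f\in J\in\mathcal I$, and by some Laurent monomials in the $g_J$.

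Let $\eta$ generate $\cF_j$ and put $\eta'=\eta/c_j$. Then $1/c_j$ is regular, and so is $\eta'(f)/g_J$ for all $f\in J\in\mathcal I$. Hence $\eta'$ maps each of the above generators into the local ring. So $\eta'$ is regular on $X_1$ and preserves $I\cO_{X_1}$. It therefore lifts to the resolution $X'$ of $(X_1,I\cO_{X_1})$, where it is tangent to $E'$. Put $\cF_j'=\mathcal C_j^{-1}\pi^*\cF_j$. All members of $\mathcal I$ contain $I$, so nothing changes outside $V(I)$.

Where $c_j$ is a unit, we have $\cF_j'=\pi^*\cF_j$ and (E2) applies. Elsewhere $\mathcal C_j$ is generated by $\eta(f)/g_J$ for some $f\in J\in\mathcal I$. Then
\[
\frac{\eta'(f)}{g_J}=\eta'\Big(\frac f{g_J}\Big)+\frac f{g_J}\cdot\frac{\eta'(g_J)}{g_J}
\]
is a unit. So either $\eta'$ does not vanish, or (E1) applies.
\end{proof}

\section{Resolution of marked data along a valuation}\label{sec:marked}

Let $L$ be a finite extension of $L_0$. Put $F=L(\tau_1,\dots,\tau_m)$ and $N=n+m$. The elements $f\tau^\alpha$ with $f\in L$ are called \emph{homogeneous}. A valuation of $F$ is \emph{Gauss} if the value of a Laurent polynomial in $\tau$ is the least value of its homogeneous terms.

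In this section $v$ is a non-trivial Gauss valuation. We embed its value group in a lexicographic power of $\R$, so that its smallest non-zero convex subgroup lies in the last factor. We write $\R$ for that factor.

Adjoin symbols $t^a$, $a\in\R$, with $t^at^b=t^{a+b}$, and let all derivations kill them. The elements $f\tau^\alpha t^a$ are again called homogeneous. Extend $v$ as a Gauss valuation by $v(t^a)=a$. Let $k$ be an uncountable algebraically closed field containing the residue field.

\subsection{Boxes}
Let $s=(t^{a_1},\dots,t^{a_q})$, where $q\geq0$ and the $a_i>0$ are independent over $\Q$. A \emph{box} $(C,\fp)$ is the local ring, at the centre of $v$, of an $R$-algebra generated by finitely many homogeneous elements. We require that $C$ be regular with fraction field $F(s)$, and that $s$ be part of a regular system of parameters.

Any finite set of positive real numbers lies in a monoid generated by $\Q$-independent positive numbers. So we can \emph{refine} $s$ to a family $s'$ in which the $s_i$, and finitely many prescribed $t^a$ with $a>0$, are monomials. The localization of $C[s']$ is a box, with the same quotient $C/(s)$. We refine freely.

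By the Jacobian criterion, the module $T_C$ of regular derivations has a homogeneous basis $\dd_1,\dots,\dd_N$, dual to the differentials of $N$ homogeneous elements. Taylor expansion at $\fp$ gives a homomorphism
\[
C\to P=k[[X_1,\dots,X_N]],\qquad f\mapsto\sum_\alpha(\dd^\alpha f\bmod\fp)\,X^\alpha/\alpha!\,,
\]
with kernel $(s)$. Each element of $T_C$ induces a formal vector field on $P$.

We shall use the following fact.
\begin{equation}\label{eq:content}
\text{After refinement, any $f\neq0$ in $C$ equals $t^\gamma f_0$ with $f_0\in C\setminus(s)$.}
\end{equation}
Indeed, let the $s^\beta$ be the minimal generators of the smallest monomial ideal in $s$ that contains $f$. Expansion in $\widehat C$ shows that $f=\sum s^\beta g_\beta$ with $g_\beta\notin(s)$. Take for $t^\gamma$ the unique $s^\beta$ of least value.

\subsection{Data and moves}
A \emph{datum} $\cD$ on $C$ is a finite family of homogeneous elements of $C$ and of $T_C$, each carrying a rational \emph{mark}. Its \emph{closure} $\cD^*$ is formed as follows. Add all homogeneous elements of $C$, with mark $0$. Then close under the operations $fg$, $f\zeta$, $\zeta(f)$ and $[\zeta,\zeta']$, for which marks add, and under sums of elements with the same mark and degree.

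A \emph{weighting} $w$ is a coordinate system $X$ of $P$ together with real weights $w_i\geq0$. Then $w(f)$ is the least weight of a monomial of $f$, and $w(\zeta)=\min_i(w(\zeta X_i)-w_i)$. A weighting is \emph{admissible} if each element of $\cD$ has weight at least its mark. The same then holds for $\cD^*$. The datum is \emph{singular} if it has an admissible weighting. In that case all elements of $\cD^*$ of positive mark vanish at the origin.

A \emph{move of length $\ell\geq0$} is the passage to a box $C'\supset C$ on which $t^{-b\ell}Q$ is regular, for every $Q\in\cD$ of mark $b$. These elements, with their old marks, form the \emph{transform} $\cD'$. The transforms of the elements of $\cD^*$ lie in $(\cD')^*$. Moves compose, and their lengths add.

\begin{proposition}\label{prop:marked}
Suppose that $\cD$ contains a function $h$ of mark $1$ with $v(h)\in\R$. Then some move makes $\cD$ non-singular.
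\end{proposition}

All data below contain such an $h$, so every move has length at most $v(h)$.

A \emph{frame of size $r$} consists of functions $x_1,\dots,x_r\in\cD^*$ of marks $d_i\geq0$, and derivations $\zeta_1,\dots,\zeta_r\in\cD^*$ of marks $-d_i$, with $\zeta_i(x_j)=\delta_{ij}$. The transform of a frame is a frame. We number it so that $d_1\leq\dots\leq d_r$.

The frame \emph{extends} if $\cD^*$ contains a function $f$ of mark $d\geq0$ and a derivation $\zeta$ of mark $-d$, such that $\zeta$ kills $x_1,\dots,x_r$ and $\zeta(f)$ is a unit. We then get a frame of size $r+1$: divide $\zeta$ by this unit, and replace each $\zeta_i$ by $\zeta_i-\zeta_i(f)\zeta$.

We prove Proposition \ref{prop:marked} by descending induction on the size of a frame.

\begin{lemma}\label{lem:full}
Proposition \ref{prop:marked} holds if $\cD$ has a frame of size $N$.
\end{lemma}
\begin{proof}
We may assume that $\cD$ is singular. Here $\zeta_i=\dd/\dd x_i$. Consider the functions of $\cD$, the $x_i$, and the $\zeta(x_i)$ for $\zeta\in\cD$. Put
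\[
\ell=\min\ \frac{v(\zeta^\alpha f)}{a-\alpha\cdot d},
\]
where $f$ runs over these functions, $a$ is the mark of $f$, and $\alpha\cdot d<a$. The minimum exists, since there are finitely many denominators and $C$ is Noetherian. Moreover $0<\ell\leq v(h)$.

Let $C'$ be the localization of $C[t^{-d_i\ell}x_i]$ at the centre of $v$. The $x_i$ with $d_i>0$, together with $s$, are part of a regular system of parameters of $C$. The equations $t^{d_i\ell}x_i'=x_i$ then show that $C'$ is a box. The $\zeta_i'=t^{d_i\ell}\zeta_i$ form a basis of $T_{C'}$.

Write one of our non-zero functions as $f=t^\gamma f_0$ on $C'$, by \eqref{eq:content}. Some $\zeta'^\alpha f_0$ is a unit, and so
\[
\gamma=\ell\,\alpha\cdot d+v(\zeta^\alpha f)\geq a\ell .
\]
Thus $t^{-a\ell}f\in C'$. Since $\zeta=\sum\zeta(x_i)\zeta_i$, the transforms of the derivations of $\cD$ are regular too. So we have a move of length $\ell$. The function attaining the minimum has positive mark, and its transform is a unit. Hence $\cD'$ is not singular.
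\end{proof}

\subsection{The critical value}
Let $\cD$ be singular, with a frame of size $r<N$. Let $T^\perp\subset T_C$ be the module of derivations killing $x_1,\dots,x_r$. For $c\geq0$, let $\cD_c$ be $\cD$ together with homogeneous generators of $T^\perp$, marked $-c$. It is singular for large $c$. In the next lemma $c$ may be any non-negative real number.

\begin{lemma}\label{lem:critical}
There is a least $c$ such that $\cD_c$ is singular. This \emph{critical value} is rational. No infinite sequence of successive transforms of $\cD$ has strictly increasing critical values.
\end{lemma}
\begin{proof}
In fixed coordinates, admissibility for $\cD_c$ is a system of rational linear inequalities in $(w_1,\dots,w_N,c)$. It depends only on finitely many monomial ideals. These are generated by the monomials occurring in each $f\in\cD$, in each $\zeta(X_i)$ with $\zeta\in\cD$, and in each $T^\perp(X_i)$. In particular the system is equivalent to a finite one.

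The frame and $T^\perp$ generate $T_C$, so admissible weights are at most $\max(c,d_1,\dots,d_r)$. Let $c_l$ decrease to the infimum $c$, with admissible weights converging to $w$. A monomial forbidden by $(w,c)$ is forbidden for all large $l$. The absence of all forbidden monomials is a countable set of algebraic conditions on the Taylor coefficients of a change of coordinates, and every finite subset can be satisfied. Since $k$ is uncountable and algebraically closed, all can be satisfied at once. So the infimum is attained. It is rational by linear programming in the coordinates just found.

For each term of an infinite sequence of transforms, record the above monomial ideals in coordinates realizing its critical value. By Maclagan's theorem \cite{Mac}, every infinite sequence of monomial ideals in $N$ variables has an infinite non-increasing subsequence. So there are indices $p<q$ such that each ideal of the $q$-th term lies in the corresponding ideal of the $p$-th. The weights of the $p$-th term are then admissible for the $q$-th, and $c_q\leq c_p$.
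\end{proof}

Now let $c$ be rational and suppose that $\cE=\cD_c$ is singular. Choose $\delta>0$ such that all marks lie in $\delta\Z$. Let $\cE^\perp$ be the set of derivations in $\cE^*$ that kill $x_1,\dots,x_r$.

Choose $\zeta_{r+1},\dots,\zeta_N\in\cE^\perp$ one after another, with independent values at $0$, each with the largest possible mark $-d_j$. Then $0\leq d_j\leq c$. Any $\zeta\in\cE^*$ of mark $b$ is the sum of $\sum_{i\leq r}\zeta(x_i)\zeta_i$ and a member of $\cE^\perp$. Hence
\begin{equation}\label{eq:adapted}
\zeta(0)\text{ is a combination of the }\zeta_i(0)\text{ with }-d_i\geq b .
\end{equation}
Put $\zeta^\alpha=\zeta_N^{\alpha_N}\cdots\zeta_1^{\alpha_1}$. The map $f\mapsto\sum(\zeta^\alpha f)(0)X^\alpha/\alpha!$ is a ring automorphism of $P$, so it defines new coordinates. The first $r$ of them are the $x_i-x_i(0)$, and we denote them by $x$. The others are denoted by $y=(y_{r+1},\dots,y_N)$. Let $w$ be the weighting with weights $d_1,\dots,d_N$ in these coordinates.

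\begin{lemma}\label{lem:weighting}
The weighting $w$ is admissible for $\cE$.
\end{lemma}
\begin{proof}
It suffices to prove that $w(f)\geq a$ if and only if $(\Pi f)(0)=0$ for all products $\Pi$ of derivations in $\cE^*$ of total mark $>-a$. The ``if'' part is the definition of $w$.

For the converse, use induction on the number of factors. Permuting the factors changes $\Pi$ by shorter products of the same mark, so it does not change $(\Pi f)(0)$. This number depends on the leftmost factor only through its value at $0$. By \eqref{eq:adapted} we can thus replace the factors, one at a time, by the $\zeta_i$, without lowering the total mark. We are left with terms $(\zeta^\alpha f)(0)$ with $\alpha\cdot d<a$, and these vanish.
\end{proof}

The \emph{leading part} $\bar Q$ of an element $Q$ of mark $b$ is its component of weight $b$. We record an observation.
\begin{itemize}
\item[($*$)] Suppose that the leading part of a function $f$ of the closure involves $y$. Then the frame extends.
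\end{itemize}
Indeed, some $\zeta^\alpha f$ is then a unit of mark $0$, and the leftmost factor of $\zeta^\alpha$ is a $\zeta_j$ with $j>r$.

If the frame does not extend in $\cE$, then all members of $\cE^\perp$ of mark $0$ vanish at the origin. In particular $d_j>0$ for $j>r$.

Define ideals of $C$ by $H_0=C$ and
\[
H_{l+1}=\big(\eta(f)\ :\ f\in H_l,\ \eta\in\cE^\perp\text{ of mark }0\big).
\]
They decrease, they have homogeneous generators, and $H_1H_l\subset H_{l+1}$. They are preserved by each $\zeta_i$ with $i\leq r$ and $d_i=0$, because $[\zeta_i,\eta]$ is again a member of $\cE^\perp$ of mark $0$.

\begin{lemma}\label{lem:hyperbolic}
Suppose that $c$ is critical and that the frame does not extend in $\cE$. Then $w(H_l)\leq c$ for all $l$.
\end{lemma}
\begin{proof}
Suppose that $w(H_l)>c$. We shall lower all the weights of the $y_j$.

Let $\fg$ be the $k$-span of the leading parts of the derivations of $\cE^*$. It is a graded Lie algebra, and its values at $0$ span the tangent space. By ($*$) it preserves $k[[x]]$. So its isotropy subalgebra at $0$ acts linearly on the space $Y=\{dx=0\}$.

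The homogeneous members of the isotropy act nilpotently on $Y$. This is clear for non-zero weight. One of weight zero has the form $\sum_{i\leq r}g_i\bar\zeta_i+\bar\eta$. Here $g_i\in k[[x]]$ vanishes at $0$, and $\bar\eta$ is a combination of leading parts of members of $\cE^\perp$ of mark $0$. The first sum acts as zero on $Y$. A product of $l$ such members of $\cE^\perp$ maps $P$ into $H_lP$. As $d_j\leq c$, it follows that $\bar\eta^{\,l}y_j=0$.

By Jacobson's form of Engel's theorem \cite[Ch.~II, \S2]{Jac}, the isotropy kills a non-zero homogeneous vector $e\in Y$. Since $\fg$ is transitive, $e$ is the value at $0$ of a unique formal vector field $\nu$ commuting with $\fg$. Explicitly, $(\Pi\nu f)(0)=(\zeta\Pi f)(0)$ for all $\Pi$ in the enveloping algebra, where $\zeta\in\fg$ has value $e$. The field $\nu$ is homogeneous of negative weight, and it kills $x$.

After renumbering the $y_j$ and dividing $y_N$ by a unit of $k[[x]]$, we have $\nu y_N=1$. Replace each other $y_j$ by $\sum_i(-y_N)^i\nu^iy_j/i!$. Then $\nu=\dd/\dd y_N$, and the coefficients of the members of $\fg$ do not involve $y_N$.

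The restriction of $\fg$ to the functions independent of $y_N$ has the same properties as $\fg$. In particular, a member of weight zero has no $\dd/\dd y_N$ component at $0$, so the isotropy gains no new element of weight zero. By induction we obtain homogeneous coordinates in which, for all $\zeta\in\fg$,
\[
\zeta(y_j)\text{ depends only on $x$ and the $y_i$ with }i<j .
\]

Now lower the weight of $y_j$ by $\epsilon_j$, where $0<\epsilon_{r+1}\ll\dots\ll\epsilon_N\ll1$. The leading parts of the functions of $\cD$, and of the $\zeta(x_i)$ for $\zeta\in\cD$, keep their weights by ($*$). The leading part of $\zeta(y_j)$ loses at most $\epsilon_j$. All other monomials had at least $\delta$ to spare. So the new weighting is admissible for $\cD$. It gives $T^\perp$ a weight at least $-\max_{j>r}(d_j-\epsilon_j)>-c$, which contradicts the minimality of $c$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:marked}}
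Assume the result for frames of size $r+1$. Let $\cD$ be singular, with a frame of size $r$ and critical value $c$. After a move we write $\cD'_c$ for the datum formed from $\cD'$ and the new module $T^\perp$. Its closure contains the transform of $\cD_c$.

It suffices to find a move after which $\cD'_c$ is not singular. Indeed, $\cD'$ is then either non-singular or has a larger critical value, and Lemma \ref{lem:critical} ends the process.

If the frame extends in $\cD_c$, the induction hypothesis gives such a move. Otherwise Lemma \ref{lem:hyperbolic} applies. Choose an integer $q$ with
\[
(q-c/\delta)\,v(\fp)>c\,v(h),
\]
where $v(\fp)$ is the least value on $\fp$. As $C/\fp^q$ is Artinian, there is an $l$ with
\begin{equation}\label{eq:artin}
H_l\subset H_{l+1}+\fp^q .
\end{equation}

We now proceed in rounds. At the start of a round we have reached a box $C'$ by a move for $\cD_c$, and we have an ideal $H'=t^{-\gamma}H_lC'$ of $C'$. Initially $C'=C$ and $\gamma=0$. If $\cD'_c$ is not singular, we are done. If the frame extends in $\cD'_c$, we are done by induction.

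Otherwise, let $w'$ be the weighting of Lemma \ref{lem:weighting} for $\cD'_c$, and put $e=w'(H')$. We shall maintain the bounds $e\leq c$ and $\gamma\leq c\,v(h)$. They hold initially, by Lemma \ref{lem:hyperbolic}.

\smallskip\noindent
{\bf Claim.} \emph{The component of weight $e$ of some element of $H'$ involves $y$.}

\smallskip
Suppose not. The members of $\cE^\perp$ of mark $0$ kill $x$ and have non-negative weight for $w'$. So $w'(t^{-\gamma}H_{l+1})>e$.

Also, $\zeta'^\alpha(t^{-\gamma}f)$ is a unit for some $f\in H_l$ and some $\alpha$ with $\alpha\cdot d=e$, where $\alpha$ involves only the transforms of $\zeta_1,\dots,\zeta_r$. The $\zeta_i$ with $d_i=0$ act first and preserve $H_l$, so we may absorb them into $f$. Then $|\alpha|\leq c/\delta$.

Write $f=f_1+g$ with $f_1\in H_{l+1}$ and $g\in\fp^q$, by \eqref{eq:artin}. The function $\zeta'^\alpha(t^{-\gamma}f_1)$ is not a unit, since $w'(t^{-\gamma}f_1)>e$. Neither is $\zeta'^\alpha(t^{-\gamma}g)$, since its value is at least $(q-c/\delta)v(\fp)-\gamma>0$. This contradiction proves the claim.

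\smallskip
Add homogeneous generators of $H'$, with mark $e$, to $\cD'_c$. The weighting $w'$ remains admissible. By the claim and ($*$), the frame extends. By induction, a move of some length $\ell$ makes the enlarged datum non-singular.

Start the next round with $H''=t^{-e\ell}H'$. If $\cD''_c$ is singular, then its weighting $w''$ is not admissible for the enlarged datum, and so $w''(H'')<e$. Thus $e$ decreases strictly from round to round. The exponent $\gamma$ is at most $c$ times the total length of the moves, so both bounds persist. Since $e$ is a non-negative multiple of $\delta$, there are only finitely many rounds. \qed

\section{Stable models}\label{sec:stable}

Let $\xi_1,\dots,\xi_m\in T_L$ be non-zero. Extend them to $F$ by $\xi_j(\tau_i)=0$, and put
\[
\theta_j=\tau_j\xi_j .
\]
A \emph{chart} is an $R$-subalgebra of $F$, with fraction field $F$, generated by finitely many homogeneous elements. A \emph{model} is a scheme with function field $F$ which is covered by spectra of charts. The torus $\mathbb G_m^m$ acts on it.

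A chart, a model or an ideal is \emph{stable} if all the $\theta_j$ preserve it. A stable model remains stable under resolution, and under the blowing-up of a stable homogeneous ideal. The \emph{join} of two models is the closure of the generic point in their product. The join of stable models is stable.

\subsection{Test functions}
The operator $\nabla=\ad\xi_j$ on $T_L/L\xi_j$ has a cyclic vector $e$, by the cyclic vector theorem. Write
\[
\nabla^{n-1}e=\sum_{i=1}^{n-1}a_i\nabla^{n-1-i}e .
\]
We call the $\tau_j^ia_i$ the \emph{coefficients} of $e$. For each $j$ fix a non-empty finite set of cyclic vectors. The set $\cT_j$ of \emph{test functions} consists of their non-zero coefficients and of all non-zero functions $\theta_j(f)/f$ with $f\in L^*$.

\begin{lemma}\label{lem:test}
Let $w$ be a valuation of $F$ or $F(s)$ which is non-negative on $h\neq0$ and on the coefficients of $e$. Suppose that $\eta=h\theta_j$ is small and that $\ad\eta$ preserves a lattice in the space of derivations. Its reduction is nilpotent if and only if $w(h)>0$ or all the coefficients of $e$ have positive value.
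\end{lemma}
\begin{proof}
The line spanned by $\eta$ and the span of $T_L$ are invariant under $\ad\eta$. The operator vanishes on $\eta$, and on the classes of the $\dd/\dd\tau_i$ in the last quotient. On the middle quotient it is $h\tau_j\nabla$. In the basis $((\tau_j\nabla)^ie)_{0\leq i\leq n-2}$, its matrix is $h$ times the companion matrix of the coefficients of $e$. Apply Lemma \ref{lem:lattice}.
\end{proof}

\begin{proposition}\label{prop:local}
If a valuation $v$ of $F$ is non-negative on all test functions, then $\cO_v$ contains a stable chart.
\end{proposition}
\begin{proof}
Both properties depend only on the values of homogeneous elements, so we may assume that $v$ is Gauss. We use induction on its rank. For the trivial valuation, invert a common denominator of the $\theta_j$ in any chart.

Let $v_1$ be the coarsening of $v$ by its smallest non-zero convex subgroup. By induction and resolution, $\cO_{v_1}$ contains a regular stable chart $R[g_1,\dots,g_l]$. Replace $g_i$ by $1/g_i$ whenever $v(g_i)<0$, and resolve. This gives a regular chart $A\subset\cO_v$ with the same local ring at the centre of $v_1$. Hence there is a homogeneous $h\in A$ with $v_1(h)=0$ such that all $h\theta_j$ are regular on $A$. In the notation of Section \ref{sec:marked}, $v(h)\in\R$.

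The local ring of $A$ at the centre of $v$ is a box. Apply Proposition \ref{prop:marked} to the datum formed by $h$ and the $h\theta_j$, all with mark $1$. We reach a box $C$ on which $h'=t^{-\ell}h$ and the $\eta_j=h'\theta_j$ are regular and form a non-singular datum.

Suppose that $v(h')>0$. By hypothesis, $v(\theta_jf)\geq v(f)$ for homogeneous $f$. Since $v$ is Gauss, this holds for all $f\in F(s)$. So the $\eta_j$ are small, and in particular they vanish at the origin of $P$. Their linear parts are nilpotent by Lemma \ref{lem:test}, and simultaneously strictly triangular by Lemma \ref{lem:solvable}. Then \eqref{eq:weights} provides an admissible weighting, which is a contradiction.

Thus $h'$ is a unit, and the $\theta_j$ are regular on $C$. The ring $C$ is a localization of an algebra $C_1\supset A$ generated by finitely many homogeneous elements. After inverting a homogeneous element outside $\fp$, the $\theta_j$ preserve $C_1$. The part of $C_1$ of degree zero in $t$ is finitely generated, by Gordan's lemma. It is a stable chart contained in $\cO_v$.
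\end{proof}

\subsection{Patching}

\begin{lemma}\label{lem:open}
Let $\pi:W\to V$ be a birational morphism of regular stable models, where $W$ is the spectrum of a chart. Then $W$ is an open subset of the blowing-up of a stable homogeneous ideal of $V$.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_l$ be homogeneous generators of the chart. Let $D$ be the least effective divisor on $V$ which bounds their poles.

The Jacobian determinant $J$ of $\pi$ satisfies $\theta_j(J)=(\operatorname{div}_V\theta_j-\operatorname{div}_W\theta_j)J$. So $\theta_j$ is tangent to each component of $\{J=0\}$. Where $J\neq0$, the morphism $\pi$ is a local isomorphism, and the $g_i$ have no pole at the image point. Hence $\pi^*D$ is supported in $\{J=0\}$, and the ideal
\[
I=\cO_V\cap\pi_*\cO_W(-\pi^*D)
\]
is stable and homogeneous. If $z$ is a local equation of $D$, then $I$ contains $z$ and the $zg_i$. Therefore $\cO_V[I/z]=\cO_V[g_1,\dots,g_l]$, which is the assertion.
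\end{proof}

\begin{proposition}\label{prop:patch}
Given finitely many stable models, there is a regular stable model $W$ such that every valuation centred on one of them is centred on $W$.
\end{proposition}
\begin{proof}
It suffices to treat two regular stable models $V_1$ and $V_2$. Let $V$ be the resolution of their join. A valuation is centred on $V$ exactly when it is centred on both $V_1$ and $V_2$.

Cover $V$ by spectra of charts. Let $I_i$ be the product of the ideals on $V_i$ that Lemma \ref{lem:open} attaches to them. Then the blowing-up of $V$ along $I_1$ is an open subset of the blowing-up $V_1'$ of $V_1$ along $I_1$. On this open subset we have the stable ideal generated by $I_2$. Its largest extension to $V_1'$ is again stable and homogeneous. Blow it up.

We obtain a stable model, proper over $V_1$, which contains as an open subset the blowing-up $V'$ of $V$ along $I_1I_2$. Do the same for $V_2$, and glue the two models along $V'$. A valuation centred on both pieces is centred on $V'$, so the result is separated. Finally, resolve it.
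\end{proof}

\section{Main result: Monomialization of $2$-symmetric tensors}\label{sec:main}

The principal directions of a tensor are defined only over a finite extension of $L_0$. So let $L/L_0$ be a finite Galois extension with group $G$, and let $R_1$ be the integral closure of $R$ in $L$. We say that $L$ is \emph{totally real} if, outside a proper sub-variety of a neighbourhood of $K$, all points of $\Spec R_1$ above real points are real.

\begin{theorem}\label{thm:fields}
Let $L$ be totally real, and let $\{\xi_1,\dots,\xi_m\}\subset T_L\setminus\{0\}$ be $G$-invariant. There is an orbifold modification $\sigma:(\wtM,\wtE)\to(U,Z)$ of a neighbourhood of $K$, with group $\{\pm1\}^m\rtimes G$, on which the elements of $L$ are meromorphic functions, with the following properties.

i) Locally, each $\xi_j$ is a Laurent monomial in $\wtE$ times a vector field $\chi_j$ which is tangent to $\wtE$ and has only simple singularities.

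ii) Locally, the Jacobian determinant of $\sigma$ and finitely many prescribed elements of $L^*$ are Laurent monomials times units.
\end{theorem}
\begin{proof}
Take the sets of cyclic vectors so that $G$ permutes them, and let $G$ permute the $\tau_j$ as it permutes the $\xi_j$.

\smallskip\noindent
{\bf Step 1: a global stable model.}
The valuation rings of $F$ containing $R$ form a closed subset of $\{0,1\}^F$, which is compact. By Proposition \ref{prop:local}, this set is covered by open sets of two kinds: the rings which omit a given test function, and the rings which contain a given stable chart. Take a finite subcover and apply Proposition \ref{prop:patch}.

We obtain finite sets $\cT_j^0\subset\cT_j$ and a regular stable model $W$ such that every valuation centred on
\[
S=\Spec R_1[\cT_1^0,\dots,\cT_m^0]
\]
is centred on $W$. We enlarge $\cT_j^0$ so that it contains all the non-zero coefficients of the chosen cyclic vectors and at least one $\theta_j(f)/f$, and so that $G$ permutes these sets. Replacing $W$ by the resolution of the join of its conjugates, we may assume that $G$ acts on $W$.

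\smallskip\noindent
{\bf Step 2: elementarity.}
Apply Proposition \ref{prop:princ} to the line fields $\cO_W\theta_j$ and to the product of the ideals of indeterminacy of the members of the $\cT_j^0$. We get a model $W'$ with line fields $\cF_j'$. At each point of $W'$, each of these test functions is regular or has a regular inverse.

Let $S^\circ\subset S$ be the open set where, for each $j$, some member of $\cT_j^0$ is a unit. Let $W^\circ\subset W'$ be the open set where all members of the $\cT_j^0$ are regular and the same condition holds. The morphism $W^\circ\to S^\circ$ is proper, by the valuative criterion.

\emph{Every $\cF_j'$ is elementary at every real point of $W^\circ$.} Otherwise, by Proposition \ref{prop:princ}, $\cF_j'$ is generated at such a point $p$ by $\theta_j$ itself, and $\theta_j$ is not elementary at $p$. By \eqref{eq:weights}, $\theta_j$ is small for a valuation centred at $p$. So no $\theta_j(f)/f$ is a unit at $p$. By Lemma \ref{lem:test}, no coefficient of a chosen cyclic vector is a unit at $p$ either. This contradicts the definition of $W^\circ$.

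\smallskip\noindent
{\bf Step 3: removing the parameters.}
The generic fibre of $W^\circ$ over $\Spec R_1$ is the torus. So there is a non-zero $f\in R$ such that, over $\{f\neq0\}$, the following holds. The ring $R_1$ is \'etale over $R$, we have $W^\circ=\Spec R_1[1/f,\tau^{\pm1}]$, and $\cF_j'$ is generated by $\xi_j$, which has no zero there. We also arrange that the prescribed elements of $L^*$ are units there, and that $\{f=0\}$ contains the sub-variety in the definition of ``totally real''.

Put $D=2\cdot n!$ and
\[
\rho_j=\sum_{\varphi\in\cT_j^0}\varphi^{D/\deg\varphi},
\]
where $\deg$ is the degree in $\tau_j$. This function has degree $D$ in $\tau_j$ and is positive on $W^\circ(\R)$. Hence
\[
W^\circ(\R)=M_1\times\R_{>0}^m,\qquad M_1=\{\rho_1=\dots=\rho_m=1\},
\]
and $M_1$ is a manifold of dimension $n$. The generators of the ring of $S$ are locally bounded over the base on $\{\rho=1\}$, and $W^\circ\to S^\circ$ is proper. So $M_1$ is proper over a neighbourhood $U$ of $K$. Outside $Z=\{f=0\}$ it is a principal covering with group $\{\pm1\}^m\rtimes G$. In particular it maps onto $U$.

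Multiply a homogeneous local generator of $\cF_j'$ by powers of the $\rho_i$ so as to make it invariant under $\R_{>0}^m$. It then has the form
\[
\chi+\sum_i b_i\,\rho_i\frac{\dd}{\dd\rho_i},
\]
where $\chi$ and the $b_i$ are defined on $M_1$. The fields $\chi$ generate a line field $\cF_j^1$ on $M_1$, which is that of $\xi_j$ outside $\{f=0\}$.

This line field is elementary. Indeed, suppose that $\chi(p)=0$. If all $b_i(p)$ vanish, the linear part of the generator is block triangular, with diagonal blocks $0$ and the linear part of $\chi$. So the latter is not nilpotent. If $b_i(p)\neq0$, consider the meromorphic function $\mu=\tau_i\rho_i^{-1/D}$ on $M_1$. The generator kills $\tau_i$, so $\chi(\mu)/\mu=-b_i/D$, and (E1) applies.

\smallskip\noindent
{\bf Step 4: normal crossings and nodes.}
Let $K_1\subset M_1$ be the preimage of $K$. Nodes are isolated zeros, so the $\cF_j^1$ have finitely many nodes in $K_1$. They all lie in $\{f=0\}$.

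At a node $p$, scale the generator so that its eigenvalues $l_1,\dots,l_n$ are positive integers. Choose formal coordinates $z_i$ which diagonalize its semisimple part. For a common multiple $l$ of the $l_i$, the ideal
\[
I_p=(z_1^{l/l_1},\dots,z_n^{l/l_n})
\]
is primary to the maximal ideal, hence analytic.

Apply Proposition \ref{prop:princ} over the ring of germs along $K_1$, one connected component at a time, to the $\cF_j^1$ and to the product of $(f)$ with all the $I_p$ and their conjugates. This gives $\wtM$, the snc-divisor $\wtE=\{f=0\}$, and elementary line fields tangent to $\wtE$.

We claim that they have no nodes. Suppose that a generator $\eta'=\mu\eta$ has a node at $p'$, where $\eta$ generates $\cF_j^1$ at the image point $p$ and $\mu$ is regular. Scale $\eta'$ so that its eigenvalues are positive. Its semisimple part grades $\widehat\cO_{p'}$. The associated valuation $w$ satisfies $w(\eta'g)=w(g)$ for every non-unit $g$.

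In particular $\eta$ has no non-constant first integral, so $\eta(p)=0$. Taking $g\in\fm_p$ of least value, we get $w(g)=w(\eta'g)\geq w(\mu)+w(g)$. So $\mu$ is a unit, and we may take $\eta'=\eta$. The injection $\widehat\cO_p\to\widehat\cO_{p'}$ commutes with the semisimple parts. Hence $p$ is a node too, and $I_p$ is principal at $p'$. A quotient of two of the $z_i^{l/l_i}$ is then a non-constant element of $\widehat\cO_{p'}$ killed by the semisimple part. This is impossible at a node, and the claim follows.

\smallskip
Finally, consider the ratio of $\xi_j$ to a local generator of its line field, the Jacobian determinant of $\sigma$, and the prescribed elements of $L^*$. By construction, each of these functions and its inverse become analytic after multiplication by a power of $f$. Since $f$ is locally a monomial times a unit, they are Laurent monomials times units.
\end{proof}

We can now prove the main result. Its setting is that of \cite[Theorem 7.1]{Gr}, with $n$ in place of $2$.

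\begin{theorem}\label{thm:main}
Let $M$ be a connected manifold of dimension $n\geq2$. Let $B$ be a vector bundle of rank $n$ over $M$, with a fibre metric $\bg$ and a $2$-symmetric tensor $\kappa$. Let $\cS:TM\to B$ be a mapping of vector bundles which is an isomorphism outside a proper sub-variety.

Every compact subset of $M$ has a neighbourhood $U$ with an orbifold modification $\sigma:(\wtM,\wtE)\to(U,Z)$ such that, near each point of $\wtM$, there are $1$-forms $\omega_1,\dots,\omega_n$ and vector fields $\chi_1,\dots,\chi_n$ with the following properties.

\smallskip
i) With $\widetilde\cS=\cS\circ D\sigma$, we have
\[
\widetilde\cS^*\bg=\sum_{i=1}^n(\cM_i\omega_i)^2,\qquad
\widetilde\cS^*\kappa=\sum_{i=1}^n\lambda_i(\cM_i\omega_i)^2 .
\]
The $\cM_i$ are monomials in $\wtE$. Each eigenvalue $\lambda_i$, and each difference $\lambda_i-\lambda_j$, is zero or a monomial times a unit.

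ii) We have $\omega_i(\chi_j)=0$ for $i\neq j$. Both $\omega_1\wedge\dots\wedge\omega_n$ and $\chi_1\wedge\dots\wedge\chi_n$ are monomials times local generators.

iii) Each $\chi_i$ is tangent to $\wtE$ and has only simple singularities.
\end{theorem}
\begin{proof}
Let $L$ be the splitting field over $L_0$ of the characteristic polynomial of $\kappa$ with respect to $\bg$. The roots $\lambda_i$ are real at every point, so $L$ is totally real. Over $L$ the form $\bg$ is anisotropic, so $\kappa$ has a $\bg$-orthogonal basis of eigenvectors. Let $\xi_1,\dots,\xi_n\in T_L$ be their preimages under $\cS$.

Apply Theorem \ref{thm:fields} to the $\xi_i$ and their conjugates. As elements of $L^*$ we prescribe the non-zero $\lambda_i$ and $\lambda_i-\lambda_j$, and the $\bg(\cS\xi_i,\cS\xi_i)$. We also prescribe the non-zero values of $\xi_1\wedge\dots\wedge\xi_n$ on a finite generating set of the module of analytic $n$-forms along $K$. This gives iii), and it shows that $\chi_1\wedge\dots\wedge\chi_n$ is monomial.

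The coframe dual to $(\chi_i)$ therefore has monomial denominators. Multiply each of its members by a Laurent monomial, so as to obtain an analytic form $\omega_i$ which is not divisible by the equation of any component of $\wtE$. Then ii) holds.

Both tensors are diagonal in the $\omega_i$. The coefficient of $\omega_i^2$ in $\widetilde\cS^*\bg$ is a Laurent monomial times a unit, and it is non-negative. After multiplying $\omega_i$ by a unit, it is the square of a Laurent monomial $\cM_i$. The forms $\cM_i\omega_i$ and the functions $\lambda_i$ are locally bounded, so all exponents are non-negative.
\end{proof}

\begin{remark}
The foliation defined by $\chi_i$ is adapted to $\wtE$ in the following sense. If $\chi_i=u\chi$ with $u(p)=0$, then elementarity forces $\chi(u)(p)\neq0$. So $\chi$ is non-singular, transverse to one local component of $\wtE$, and tangent to the others. At all other points $\chi_i$ itself generates the foliation, and every component of $\wtE$ is invariant. For $n=2$, the foliations of $\omega_1$ and $\omega_2$ are those of $\chi_2$ and $\chi_1$, so they have simple singularities adapted to $\wtE$.
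\end{remark}

\appendix
\section{Tensors on singular sub-varieties}\label{app:singular}

\begin{proof}[Proof of Theorem \ref{thm:simpler}]
The sub-variety $X_0$ has a resolution $\pi:M\to X_0$ on which its Gauss mapping extends analytically \cite[Proposition A.2]{Gr}, \cite{BBGM}. The extension defines a sub-bundle $B\subset\pi^*TM_0$ of rank $n$. The differential of $\pi$ is a mapping $\cS:TM\to B$ which is generically an isomorphism. Restrict $\bg_0$ and $\kappa$ to $B$. Then apply Theorem \ref{thm:main} to each of the finitely many components of $M$ which meet the preimage of the given compact set.
\end{proof}

\section{Non-degenerate points may have to be modified}\label{app:example}

One would like to take for $Z$ the locus where $\cS$ degenerates or eigenvalues collide. This is not possible in general.

On $\R^4$, with coordinates $(u,s,x,y)$, let
\[
\xi_1=\dd_u+x\dd_y,\qquad \xi_2=s^2\dd_s+y\dd_x,\qquad \xi_3=\dd_x,\qquad \xi_4=\dd_y .
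\]
Let $B$ be the trivial Euclidean bundle with basis $(e_i)$. Put $\cS(\xi_i)=s^2e_i$ and $\kappa=\operatorname{diag}(1,2,3,4)$. Then $\cS$ is analytic, and it is an isomorphism for $s\neq0$.

\begin{proposition}
No orbifold modification of a neighbourhood of the origin with $Z=\{s=0\}$ satisfies the conclusion of Theorem \ref{thm:main} for these data.
\end{proposition}
\begin{proof}
Suppose that one does. Lift to $\wtM$ a piece of the half-plane $H=\{x=y=0,\ s>0\}$. By the Puiseux theorem with parameters \cite{Paw}, near a generic value of $u$ the lift extends to $s=0$ as an analytic mapping $\gamma(u,r)$, where $s=r^q$. We work over the field of meromorphic germs in $(u,r)$, valued by the order in $r$.

Write $\chi_1=\mu_1\xi_1$ and $\chi_2=\mu_2\,\xi_2/s$. These fields are tangent to $H$, where they restrict to $\mu_1\dd_u$ and $\mu_2\,s\dd_s$. The bundle $\gamma^*T\wtM$ gives a lattice. Its image $\Lambda$ in the normal plane of $H$ is preserved by $\mu_1\ad\xi_1$ and by $\mu_2\ad(\xi_2/s)$.

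Suppose that $\mu_j$ has positive order. Then $\chi_j|_H$ is small, so $\chi_j$ vanishes at the points $\gamma(u,0)$. On the tangent plane of $H$, the operator $\ad\chi_j$ has nilpotent reduction in the basis formed by $\chi_j$ and by $s\dd_s$ or $\dd_u$. The same holds on the normal plane, in a basis $(s^a\dd_x,\dd_y)$ for a suitable integer $a$. By Lemma \ref{lem:lattice}, $\chi_j$ is not elementary at these points, which is a contradiction.

Hence $\mu_1$ and $\mu_2$ have non-positive order, and $\Lambda$ is preserved by $\ad\xi_1$ and $\ad(\xi_2/s)$. But
\[
[\xi_1,\xi_2/s]=(x\dd_x-y\dd_y)/s
\]
acts linearly on the normal plane, with eigenvalues $\pm1/s$. It cannot preserve a lattice.
\end{proof}

\begin{thebibliography}{ABTW}
\bibitem[ABTW]{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin, J. W{\l}odarczyk, \emph{Principalization on logarithmically foliated orbifolds}, arXiv:2503.00926.
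\bibitem[ATW]{ATW} D. Abramovich, M. Temkin, J. W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024), 1557--1587.
\bibitem[ABR]{ABR} C. Andradas, L. Br\"ocker, J. M. Ruiz, \emph{Constructible sets in real geometry}, Springer, 1996.
\bibitem[Be]{Be} A. Bella\"{\i}che, \emph{The tangent space in sub-Riemannian geometry}, in: Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996.
\bibitem[BBGM]{BBGM} A. Belotto da Silva, E. Bierstone, V. Grandjean, P. D. Milman, \emph{Resolution of singularities of the cotangent sheaf of a singular variety}, Adv. Math. 307 (2017), 780--832.
\bibitem[CRS]{CRS} F. Cano, C. Roche, M. Spivakovsky, \emph{Reduction of singularities of three-dimensional line foliations}, arXiv:1009.1348.
\bibitem[EC]{EC} \emph{Entire curves on surfaces of general type}, preprint, arXiv:2612.24584.
\bibitem[Fr]{Fr} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967), 118--138.
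\bibitem[GL]{GL} R. G\'erard, A. H. M. Levelt, \emph{Invariants mesurant l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations diff\'erentielles lin\'eaires}, Ann. Inst. Fourier 23 (1973), 157--195.
\bibitem[Gr]{Gr} V. Grandjean, \emph{Monomialization of singular metrics on real surfaces}, arXiv:1505.05167.
\bibitem[Gr2]{Gr2} V. Grandjean, \emph{Re-parameterizing and reducing families of normal operators}, arXiv:1710.02884.
\bibitem[Hig]{Hig} G. Higman, \emph{Ordering by divisibility in abstract algebras}, Proc. London Math. Soc. (3) 2 (1952), 326--336.
\bibitem[HP]{HP} W.-C. Hsiang, V. Pati, \emph{$L^2$-cohomology of normal algebraic surfaces I}, Invent. Math. 81 (1985), 395--412.
\bibitem[Jac]{Jac} N. Jacobson, \emph{Lie algebras}, Interscience, 1962.
\bibitem[Ji]{Ji} Y. Jiang, \emph{Local resolution of the second log-Fitting ideal}, arXiv:2611.04723.
\bibitem[KP]{KP} K. Kurdyka, L. Paunescu, \emph{Hyperbolic polynomials and multiparameter real-analytic perturbation theory}, Duke Math. J. 141 (2008), 123--149.
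\bibitem[Mac]{Mac} D. Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. 129 (2001), 1609--1615.
\bibitem[Mat]{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.
\bibitem[MP]{MP} M. McQuillan, D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013), 279--319.
\bibitem[Na]{Na} M. Nagata, \emph{Imbedding of an abstract variety in a complete variety}, J. Math. Kyoto Univ. 2 (1962), 1--10.
\bibitem[Pan]{Pan} D. Panazzolo, \emph{Resolution of singularities of real-analytic vector fields in dimension three}, Acta Math. 197 (2006), 167--289.
\bibitem[Paw]{Paw} W. Paw{\l}ucki, \emph{Le th\'eor\`eme de Puiseux pour une application sous-analytique}, Bull. Polish Acad. Sci. Math. 32 (1984), 555--560.
\bibitem[Se]{Se} A. Seidenberg, \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}, Amer. J. Math. 90 (1968), 248--269.
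\bibitem[Te]{Te} M. Temkin, \emph{Functorial desingularization over $\mathbf Q$: boundaries and the embedded case}, Israel J. Math. 224 (2018), 455--504.
\bibitem[Wl]{Wl} J. W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.
\end{thebibliography}
\end{document}
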